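\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\sN}{\mathsf N}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Mint}{M^{\rm int}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}

\title[Local rigidity of homogeneous elastic solids]{Local rigidity of
homogeneous solids for the anisotropic elastic Calder\'on problem}
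\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every homogeneous elastic solid in $\R^3$ which is not an affine
image of an isotropic one is locally rigid for the static Dirichlet-to-Neumann
map: a nearby tensor with 21 arbitrary smooth components and the same boundary
data coincides with it. For isotropic solids, the same is true once a single
modulus is known, or bounded from one side. Both results come with logarithmic
stability. They rest on a general theorem: at any constant coefficient system
with a well-posed Dirichlet problem, injectivity of the linearization implies
local rigidity.
\end{abstract}

\maketitle

\section{Introduction}

Let $M\subset\R^3$ be a compact connected domain with smooth boundary. An
elasticity tensor $A=(A_{ijkl})$ is a real symmetric bilinear form on the space
$\Sym$ of symmetric $3\times3$ matrices. It has 21 independent components. For a
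positive definite tensor field $A$ on $M$, the static Dirichlet-to-Neumann (DN)
map sends a boundary displacement to the resulting traction:
\[
\Lambda_Af=(Ae(u))\nu|_{\partial M},\qquad
\diver(Ae(u))=0\ \text{ in }M,\quad u|_{\partial M}=f.
\]
Here $e(u)$ is the symmetrized gradient and $\nu$ is the outer unit normal. We ask
whether a constant tensor $A_0$ is the only nearby tensor field with DN map
$\Lambda_{A_0}$. We prove that it is, for every $A_0$ outside an explicit
seven-dimensional family. Inside that family, one scalar constraint suffices.

The nonlinear part of the proof does not use the structure of elasticity, so we
state it first, for a general system and a smooth compact domain $M\subset\R^n$.
All dot products are bilinear. Let $\D=\D(\partial)$ be a $d\times N$ matrix of
constant coefficient differential operators, injective on $C_0^\infty$, and let
$\D^t=\D(-\partial)^\top$. We consider the systems $\D^t(A\D u)=0$, where
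$A\in L^\infty(M;\C^{d\times d})$. Let $\HH$ and $\HH_0$ be the closures in
$L^2(M;\C^d)$ of $\D C^\infty(\R^n)$ and $\D C_0^\infty(\Mint)$. The Dirichlet
problem for $A$ is \emph{well posed} if the form $\int_MAE\cdot E'\dd x$ defines
an isomorphism of $\HH_0$ onto its dual. This is an open condition in $L^\infty$.
When it holds, for each $F\in\HH$ there is a unique $E\in F+\HH_0$ with
$\D^t(AE)=0$ in $\Mint$. The DN map is the bilinear form
\[
\Lambda_A(F,F')=\int_MAE\cdot F'\dd x,\qquad F,F'\in\HH,
\]
which depends only on the boundary values, that is, on $F,F'$ modulo $\HH_0$.
Its derivative $\dot\Lambda$ at $A_0$ sends $B$ to the form
$\int_MBE\cdot E'\dd x$, where $E$ and $E'$ solve the Dirichlet problems for
$A_0$ and $A_0^\top$.

\begin{theorem}\label{thm1}
Let $A_0$ be constant, with a well-posed Dirichlet problem. Let
$V\subset\C^{d\times d}$ be a linear subspace such that $\dot\Lambda$ is
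injective on $C_0^\infty(\Mint;V)$. Then there exist an integer $s$ and
$\eps_0,C>0$ such that, if $A-A_0$ takes values in $V$ and
$\|A-A_0\|_{C^s(M)}<\eps_0$, then
\begin{equation}\label{stab}
\|A-A_0\|_{L^\infty(M)}\le C\,\big|\log\|\Lambda_A-\Lambda_{A_0}\|\big|^{-1}.
\end{equation}
In particular, $\Lambda_A=\Lambda_{A_0}$ implies $A=A_0$.
\end{theorem}

The perturbation may change the principal part, and it need not vanish at the
boundary. The theorem applies to strongly elliptic systems of any order, and to
Maxwell's equations with $\D u=(\curl u,u)$, away from resonant frequencies.

The proof has an analytic half and an algebraic half. The analytic half follows
the scheme of Mu\~noz-Thon and Stefanov \cite{MS} and Lin \cite{Lin} for the
Laplacian. One extends the difference of two solutions with the same boundary
value by zero and estimates it with exponential weights of limited size. This
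bounds the low frequencies of $A-A_0$ quadratically, and smoothness controls the
others. For a general system there are no explicit test solutions to use here.
The algebraic half replaces them: we show that mere injectivity of $\dot\Lambda$
produces solutions whose products give a prescribed Fourier mode, with phases and
amplitudes that grow only polynomially in the frequency.

Our main result concerns elasticity in $\R^3$. We call a constant tensor
\emph{affinely isotropic} if
\[
A_{ijkl}=\lambda g_{ij}g_{kl}+\mu(g_{ik}g_{jl}+g_{il}g_{jk})
\]
for some positive definite matrix $g$. It is isotropic when $g=\Id$. In the next
two theorems, DN maps are measured in the operator norm from $H^{1/2}$ to
$H^{-1/2}$.

\begin{theorem}\label{thm2}
Let $A_0$ be a constant positive definite elasticity tensor on $\R^3$ which is not
affinely isotropic. There exist $s$, $\eps_0$ and $C$, depending on $M$ and $A_0$,
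such that \eqref{stab} holds for every elasticity tensor field $A$ with
$\|A-A_0\|_{C^s(M)}<\eps_0$. In particular, $\Lambda_A=\Lambda_{A_0}$ implies
$A=A_0$.
\end{theorem}

No symmetry is imposed on $A$, and no genericity on $A_0$. For example, $A_0$ can
be any cubic crystal that is not isotropic. It can also be any transversely
isotropic solid other than an isotropic one stretched along the axis. The
characteristics of $A_0$ are allowed to be double, and this is the harder case of
the proof.

The change of variables $x=Ty$, $\tilde u(y)=T^\top u(Ty)$, with $g=TT^\top$,
reduces the remaining backgrounds to isotropic ones. Define a quartic polynomial
with values in elasticity tensors by
\begin{equation}\label{K0}
K_0(\xi)_{ijkl}=Q_{ik}Q_{jl}+Q_{il}Q_{jk}-(\xi\cdot\xi)^2\delta_{ij}\delta_{kl},
\qquad Q=Q(\xi)=(\xi\cdot\xi)\Id-2\xi\otimes\xi.
\end{equation}

\begin{theorem}\label{thm3}
Let $A_0$ be constant, isotropic and positive definite.

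{\rm(a)} We have $\dot\Lambda(K_0(\partial)\phi)=0$ for every
$\phi\in C_0^\infty(\Mint)$.

{\rm(b)} Let $\ell$ be a real linear functional on elasticity tensors with
$\ell(K_0(\xi))\not\equiv0$. There exist $s$, $\eps_0$ and $C$ such that
\eqref{stab} holds for every elasticity tensor field $A$ satisfying
\[
\|A-A_0\|_{C^s(M)}<\eps_0,\qquad \ell(A(x))\ge\ell(A_0)\quad\text{in }M.
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $A_0$ be as in Theorem~\ref{thm3}. If $A$ is sufficiently close to $A_0$ in
$C^s(M)$, with $s$ large, and $\Lambda_A=\Lambda_{A_0}$, then each of the
following conditions implies $A=A_0$:

{\rm(i)} one of the 21 components of $A-A_0$ does not change sign in $M$;

{\rm(ii)} every $A(x)$ is invariant under the reflection $x_3\mapsto-x_3$;

{\rm(iii)} every $A(x)$ has cubic symmetry, with unknown axes depending on $x$.
\end{corollary}

Case (ii) contains the monoclinic, orthotropic and transversely isotropic tensors
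with known axes.

These are rigidity results: one of the two tensors is the constant background.
The index $s$ is not explicit. Also, Theorem~\ref{thm3}(a) is a statement about
the linearization, and we do not decide whether the constraint in (b) can be
dropped for the nonlinear problem.

\subsection*{Previous work}
For isotropic conductivities, Calder\'on \cite{Cal} proved injectivity of the
linearization at a constant, and Sylvester and Uhlmann \cite{SU87} proved global
uniqueness. The Euclidean metric was shown to be locally rigid among anisotropic
metrics in \cite{MS,Lin}, and \cite{MS} covers conformally Euclidean metrics as
well. Global uniqueness for smooth metrics has since been established in the
preprints \cite{OA1,CFKU}. Those papers concern operators whose principal part is
the Laplacian of one metric, whereas the characteristic set in anisotropic
elasticity is a sextic. The passage from linearized to nonlinear uniqueness in
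\cite{SU09} needs a H\"older type estimate for the linearization. Such estimates
are not available for Calder\'on type problems, which are exponentially unstable
\cite{Man}. Theorem~\ref{thm1} needs no estimate as a hypothesis.

In static isotropic elasticity, Ikehata \cite{Ike} solved the linearized problem
at a constant background. Uniqueness for a nearly constant shear modulus is due to
Nakamura and Uhlmann \cite{NU} and Eskin and Ralston \cite{ER}, and global
uniqueness is the subject of the preprint \cite{OA2}. For anisotropic tensors in
three dimensions, there are boundary determination results in the transversely
isotropic case \cite{NTU}, and uniqueness for piecewise constant tensors
\cite{CHN}. Yang and Zhai \cite{YZ} proved injectivity of $\dot\Lambda$ at a
homogeneous isotropic solid on transversely isotropic perturbations with a known
axis. Corollary~\ref{cor}(ii) gives a nonlinear version of their result, with 13
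unknown functions instead of 5. Linearized results with dynamic data are in
\cite{LMOSZ}.

The closest work is that of Diao and Durdiev \cite{DD}. They study local recovery
of all 21 components near a constant background from finitely many boundary
energies, a finite-dimensional problem, in terms of the kernel of $\dot\Lambda$.
The affinely isotropic tensors already appear there as the exceptional
backgrounds. We give our own proofs of the facts about $\dot\Lambda$ that we need,
but claim no priority for that dichotomy. What is new in Theorems~\ref{thm2}
and~\ref{thm3} is nonlinear rigidity in a full neighborhood in $C^s$.

\section{Proof of Theorem~\ref{thm1}}\label{sec2}

Write $B=A-A_0$, extended by zero outside $M$, and set
\[
m=\|B\|_{L^\infty},\qquad \delta=\|\Lambda_A-\Lambda_{A_0}\|.
\]
For small $m$ we have $\delta\le Cm<1/2$. For later use, we do not assume that $B$
takes values in $V$. We assume only that, with a fixed $C_*$,
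\begin{equation}\label{near}
\int_M\dist(B(x),V)\dd x\le C_*(m^2+\delta).
\end{equation}
The positive constants $C,c,k$ depend on $M,\D,A_0,V,C_*$ and may change from line
to line. Norms without a subscript are $L^2(M)$ norms, and
$\langle z\rangle=(1+|z|^2)^{1/2}$. Set
\[
P(\zeta)=\D(-\zeta)^\top A_0\D(\zeta).
\]
A \emph{pair of solutions} is a pair of smooth functions $(u,v)$ with
$P(\partial)u=0$ and $P(-\partial)^\top v=0$.

\subsection{A weighted estimate}
For a polynomial $q$ on $\C^n$ of degree at most $k$, let
$\tilde q(\zeta)=\max_{|z|\le1}|q(\zeta+z)|$. Equivalence of norms on such
polynomials gives
\begin{equation}\label{tilde}
\tilde q(\zeta+z)\le C\langle z\rangle^k\tilde q(\zeta),
\qquad\text{and}\qquad \inf\tilde q>0\ \text{ if }q\ne0.
\end{equation}
The next lemma is classical; see \cite[Section~7.3]{H1}.

\begin{lemma}\label{circle}
For each $\zeta$ there is $z$ with $|z|\le1$ such that
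$|q(\zeta+tz)|\ge c\,\tilde q(\zeta)$ for all $t\in\C$ with $|t|=1$. Hence, for
every entire function $h$,
\[
\tilde q(\zeta)|h(\zeta)|\le C\max_{|z|\le1}|(qh)(\zeta+z)|.
\]
\end{lemma}

\begin{proof}
Let the maximum defining $\tilde q(\zeta)$ be attained at $z_0$, and let $t_j$ be
the roots of $t\mapsto q(\zeta+tz_0)$. Choose $r\in[1/2,1]$ at distance at least
$1/(4k+4)$ from all $|t_j|$. For $|t|=r$ we have
$|1-t_j|\le|t-t_j|+2\le(8k+9)|t-t_j|$. Thus $z=rz_0$ works. The second claim
follows from the maximum principle.
\end{proof}

\begin{lemma}\label{weighted}
Let $W\in\HH_0$ and $F\in L^2(M)$, extended by zero, satisfy $\D^t(A_0W)=\D^tF$
in $\R^n$. Then
\[
\|e^{-a\cdot x}W\|\le C\langle a\rangle^k\|e^{-a\cdot x}F\|,\qquad a\in\R^n.
\]
\end{lemma}

\begin{proof}
Set $p=\det P$ and $\mathcal N(\zeta)=\D(\zeta)\adj P(\zeta)\,\D(-\zeta)^\top$.
First, $p\not\equiv0$. Otherwise $Pb=0$ for a nonzero polynomial vector $b$. For
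$0\ne\phi\in C_0^\infty(\Mint)$, the nonzero function $w=b(\partial)\phi$ would
then solve $P(\partial)w=0$. Well-posedness would give $\D w=0$, contradicting the
injectivity of $\D$.

For $\phi\in C_0^\infty(\Mint;\C^d)$, the function $w=\adj P(\partial)\D^t\phi$
satisfies $\D w=\mathcal N(\partial)\phi$ and $\D^t(A_0\D w)=\D^tp(\partial)\phi$.
By well-posedness, $\|\mathcal N(\partial)\phi\|\le C\|p(\partial)\phi\|$. Take
for $\phi$ a coordinate vector times $e^{\ii\omega\cdot x}\phi_0$, with
$\omega\in\R^n$ and a fixed $\phi_0\ne0$. Since $q\mapsto\|q(\partial)\phi_0\|$ is
a norm on polynomials of bounded degree, we get
$\tilde{\mathcal N}_{ij}(\ii\omega)\le C\tilde p(\ii\omega)$. By \eqref{tilde},
\begin{equation}\label{weaker}
\tilde{\mathcal N}_{ij}(a+\ii\omega)\le C\langle a\rangle^k\,\tilde p(a+\ii\omega).
\end{equation}

The identity $p(\partial)W=\mathcal N(\partial)A_0W$ holds for $W=\D w$, and so
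for all $W\in\HH_0$ by density. With our hypothesis, it gives
$p(\partial)W=\mathcal N(\partial)F$. The entire functions
$W^\sharp(\zeta)=\int e^{-\zeta\cdot x}W\dd x$ and $F^\sharp$ therefore satisfy
$pW^\sharp=\mathcal NF^\sharp$. Lemma~\ref{circle}, \eqref{weaker} and the mean
value inequality imply
\[
|W^\sharp(a+\ii\omega)|^2\le C\langle a\rangle^{2k}
\int_{z\in\C^n,\,|z|\le2}|F^\sharp(a+\ii\omega+z)|^2\dd z.
\]
Integrate in $\omega$ and use Plancherel's theorem. The factors
$e^{-x\cdot\Re z}$ are bounded on $M$, and the lemma follows.
\end{proof}

\subsection{The quadratic estimate}
The following lemma is the counterpart, for systems and inexact data, of the
corrector estimates in \cite{MS,Lin}.

\begin{lemma}\label{quadratic}
Let $(u,v)$ be a pair of solutions on $\R^n$. If $a\in\R^n$ and
$\langle a\rangle^km\le c$, then
\[
\Big|\int_MB\D u\cdot\D v\dd x\Big|\le
C\big(\langle a\rangle^km^2+e^{C|a|}\delta\big)
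\|e^{-a\cdot x}\D u\|\,\|e^{a\cdot x}\D v\|.
\]
\end{lemma}

\begin{proof}
Let $E_0=\D u|_M$, and let $E=E_0+W$, with $W\in\HH_0$, solve the Dirichlet
problem for $A$. There is $G\in L^2(M)$ with $\|G\|\le\delta\|E_0\|$ and
$(\Lambda_A-\Lambda_{A_0})(E_0,F')=\int_MG\cdot F'\dd x$ for $F'\in\HH$. By the
definition of the DN maps,
\begin{equation}\label{corrector}
\int_MA_0W\cdot\D\phi\dd x=\int_M(G-BE_0-BW)\cdot\D\phi\dd x,
\qquad\phi\in C^\infty(\R^n).
\end{equation}
So Lemma~\ref{weighted} applies with $F=G-BE_0-BW$. Since
$\langle a\rangle^km\le c$, the term $BW$ can be absorbed, and
\[
\|e^{-a\cdot x}W\|\le C\langle a\rangle^k
\big(m\|e^{-a\cdot x}E_0\|+\|e^{-a\cdot x}G\|\big).
\]
Also, $\|e^{-a\cdot x}G\|\le e^{C|a|}\delta\|e^{-a\cdot x}E_0\|$. For $\phi=v$,
the left side of \eqref{corrector} vanishes. Thus
$\int_MBE_0\cdot\D v\dd x=\int_M(G-BW)\cdot\D v\dd x$, and Cauchy--Schwarz
completes the proof.
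\end{proof}

\subsection{Products of solutions}
We call a polynomial $K(\xi)=\sum K_\alpha\xi^\alpha$ with matrix coefficients a
\emph{relation} if
\begin{equation}\label{relation}
\sum_\alpha\partial^\alpha\big(K_\alpha\D u\cdot\D v\big)=0
\end{equation}
for every pair of solutions on a ball. The proof below uses the duality between
polynomial modules and exponential polynomial solutions that underlies the
Ehrenpreis--Palamodov theory.

\begin{lemma}\label{algebra}
The following are equivalent.

{\rm(i)} The map $\dot\Lambda$ is injective on $C_0^\infty(\Mint;V)$.

{\rm(ii)} There is no nonzero relation with values in $V$.

{\rm(iii)} There are a polynomial $q\ne0$ and constants $C,k$ with the following
property. For each $\ell$ in a fixed basis of $V^*$ and each $\xi\in\C^n$ with
$q(\xi)\ne0$, there are at most $C$ pairs of solutions
\[
u_j=e^{\zeta_j\cdot x}u_j^\flat(x),\qquad v_j=e^{(\xi-\zeta_j)\cdot x}v_j^\flat(x)
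\]
such that
\begin{equation}\label{mode}
\sum_jS\D u_j\cdot\D v_j=\ell(S)e^{\xi\cdot x}\qquad\text{for all }S\in V.
\end{equation}
Here $u_j^\flat,v_j^\flat$ are polynomials of degree at most $k$. Their
coefficients, and $|\zeta_j|$, are bounded by
$C(1+\langle\xi\rangle^k/|q(\xi)|)$.
\end{lemma}

\begin{proof}
(iii)$\Rightarrow$(i). If $\dot\Lambda(B)=0$, then \eqref{mode} gives
$\int e^{\xi\cdot x}B\dd x=0$ whenever $q(\xi)\ne0$. So $B=0$.

(i)$\Rightarrow$(ii). Let $K\ne0$ be a relation with values in $V$. Take
$\phi\ne0$ smooth and supported in an open ball whose closure lies in $\Mint$, and
set $B=K(-\partial)\phi\ne0$. Let $E,E'\in\HH$ be solutions for $A_0$ and
$A_0^\top$. On the ball, their mollifications satisfy every constant coefficient
equation that annihilates the range of $\D$. By the Ehrenpreis--Malgrange theorem
on convex sets \cite[Section~7.6]{H2}, they are therefore of the form $\D u$,
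$\D v$ with $u,v$ smooth, and $(u,v)$ is a pair of solutions. Integrating
\eqref{relation} against $\phi$ and removing the mollification gives
$\dot\Lambda(B)=0$.

(ii)$\Rightarrow$(iii). Let $\mathcal R=\C[\xi,\zeta]$ and $\eta=\xi-\zeta$. A
matrix $Z(\zeta,\eta)\in\mathcal R^{N\times N}$ acts on $(u,v)$ by
\[
Z[u,v](x)=\tr\big(Z(\partial_x,\partial_y)\,u(x)v(y)^\top\big)\big|_{y=x}.
\]
Multiplying $Z$ by $\xi_i$ differentiates $Z[u,v]$ in $x_i$. The matrix
$Z_S=\D(\eta)^\top S\D(\zeta)$ gives $Z_S[u,v]=S\D u\cdot\D v$. The matrices
$XP(\zeta)+P(-\eta)Y$, with $X,Y\in\mathcal R^{N\times N}$, annihilate all pairs
of solutions. They form a submodule $\mathcal I$, and we set
$\mathcal M=\mathcal R^{N\times N}/\mathcal I$.

Let $S_1,\dots,S_r$ be a basis of $V$. By (ii), the classes of the $Z_{S_i}$ in
$\mathcal M$ are linearly independent over $\C[\xi]$. Let $\mathbb K$ be the
algebraic closure of $\C(\xi)$. The classes remain independent over $\mathbb K$ in
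$\mathcal M'=\mathbb K\otimes_{\C[\xi]}\mathcal M$, which is a finitely generated
$\mathbb K[\zeta]$-module.

The maximal ideals of $\mathbb K[\zeta]$ are the ideals $\mathfrak m_z$ of points
$z\in\mathbb K^n$. By Krull's intersection theorem \cite[Section~5.3]{Eis}, an
element of $\bigcap_k\mathfrak m_z^k\mathcal M'$ vanishes in the localization at
$\mathfrak m_z$. Hence $\bigcap_{z,k}\mathfrak m_z^k\mathcal M'=0$. The span of
the $Z_{S_i}$ has finite dimension over $\mathbb K$, so it embeds in a finite sum
$\bigoplus_j\mathcal M'/\mathfrak m_{\zeta_j}^{k+1}\mathcal M'$. Consequently, for
each $\ell$ there are functionals
\[
\lambda_j(Z)=\sum_{|\alpha|\le k}
\tr\big(c_{j\alpha}\,\partial_\zeta^\alpha Z(\zeta,\xi-\zeta)\big)\big|_{\zeta=\zeta_j},
\qquad c_{j\alpha}\in\mathbb K^{N\times N},
\]
such that
\begin{equation}\label{dual}
\lambda_j(\mathcal I)=0,\qquad\sum_j\lambda_j(Z_S)=\ell(S)\quad\text{for }S\in V.
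\end{equation}

We now give $\xi$ a numerical value. Choose a nonzero $q\in\C[\xi]$ such that
$q\theta$ is integral over $\C[\xi]$ for each of the finitely many entries
$\theta$ of the $\zeta_j$ and $c_{j\alpha}$. The ring generated by $\C[\xi,1/q]$
and these entries is integral over $\C[\xi,1/q]$. By the lying-over theorem
\cite[Section~4.4]{Eis}, evaluation at any point $\xi\in\C^n$ with $q(\xi)\ne0$
extends to a homomorphism from this ring to $\C$. It preserves \eqref{dual}. The
value of $q\theta$ is a root of a monic polynomial whose coefficients are
polynomials in $\xi$. So the values of the entries satisfy
$|\theta|\le C\langle\xi\rangle^k/|q(\xi)|$.

With these values, set
\[
U_j(x,y)=e^{\zeta_j\cdot x+(\xi-\zeta_j)\cdot y}\sum_\alpha c_{j\alpha}(x-y)^\alpha.
\]
Then
\[
\tr\big(Z(\partial_x,\partial_y)U_j\big)
=\lambda_j\big(e^{\zeta\cdot x+(\xi-\zeta)\cdot y}Z\big).
\]
As $\lambda_j$ sees only a finite jet, the right side vanishes for
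$Z\in\mathcal I$. Thus $P(\partial_x)U_j=0$ and $P(-\partial_y)^\top U_j^\top=0$.
For $Z=Z_S$ and $y=x$, the sum over $j$ equals $\ell(S)e^{\xi\cdot x}$.

Finally, let $\mathcal P$ be the space of $\C^N$-valued polynomials of degree at
most $k$, with a fixed inner product. The polynomial factor of $U_j$ lies in
$\mathcal P\otimes\mathcal P$. By the two equations, it lies in
$\mathcal P_1\otimes\mathcal P_2$, where $\mathcal P_1$ and $\mathcal P_2$ consist
of the amplitudes of solutions of the two systems with phases $\zeta_j$ and
$\xi-\zeta_j$. Expanding it in orthonormal bases of $\mathcal P_1$ and
$\mathcal P_2$ gives \eqref{mode} with the stated bounds.
\end{proof}

\subsection{Estimates on the Fourier transform}

\begin{lemma}\label{fourier}
There is an integer $\kappa\ge1$ such that, if $R\ge1$ and $R^\kappa m\le c$, then
\[
\int_{|\omega|\le R}|\widehat B(\omega)|\dd\omega\le
C\big(R^\kappa m^2+e^{CR^\kappa}\delta\big).
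\]
\end{lemma}

\begin{proof}
Let $\omega\in\R^n$, $|\omega|\le R$. By Lemma~\ref{circle} and \eqref{tilde},
there is a circle of radius at most one, centered at $-\ii\omega$, on which
$|q|\ge c$. For $\xi$ on this circle, take the solutions in
Lemma~\ref{algebra}(iii) and set $a=\Re\zeta_j$. Since $|\Re\xi|\le1$,
\[
|a|+|e^{-a\cdot x}\D u_j|+|e^{a\cdot x}\D v_j|\le CR^k\quad\text{on }M.
\]
Write $B=B_V+B'$, where $B_V$ is the orthogonal projection onto $V$. Apply
\eqref{mode} with $S=B_V(x)$ and integrate over $M$. Lemma~\ref{quadratic}
estimates the integrals of $B\D u_j\cdot\D v_j$, and \eqref{near} estimates all
terms containing $B'$. After increasing $k$, we obtain
\[
\Big|\int e^{\xi\cdot x}B\dd x\Big|\le C\big(R^km^2+e^{CR^k}\delta\big)
\qquad\text{if }R^km\le c.
\]
By the maximum principle, the same bound holds at the center of the circle.
Integrate in $\omega$ and take $\kappa=k+n$.
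\end{proof}

\subsection{Completion of the proof}
Set $s=4\kappa$. The domain $M$ satisfies a uniform interior cone condition. So
there are finitely many convex cones $\mathcal K$ of finite height, with vertex at
$0$, such that each $x\in M$ has $x+\mathcal K\subset M$ for one of them. In each
cone, choose $\psi\in C_0^\infty$ with integral one and with vanishing moments of
orders $1,\dots,s-1$. By Taylor's formula, for $0<h\le1$,
\[
|B(x)|\le\Big|\int B(x+hy)\psi(y)\dd y\Big|+Ch^s\|B\|_{C^s(M)}.
\]
The integral is bounded by
$C\int|\widehat B(\omega)||\widehat\psi(-h\omega)|\dd\omega$. Take $h=R^{-1/2}$.
Since $|\widehat B|\le Cm$ and $\widehat\psi$ decays rapidly, the frequencies
$|\omega|>R$ contribute at most $Cm/R$. Lemma~\ref{fourier} then gives
\begin{equation}\label{final}
m\le C_1\big(R^\kappa m^2+R^{-1}m+R^{-2\kappa}\|B\|_{C^s(M)}
+e^{C_1R^\kappa}\delta\big)
\end{equation}
for $R\ge1$ and $R^\kappa m\le c$.

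Suppose that $m>0$. Fix $\theta=\min\{c,1/(4C_1)\}$ and choose
$R^\kappa=\theta/m$. The first three terms on the right of \eqref{final} are at
most
\[
\frac m4,\qquad C_1(m/\theta)^{1/\kappa}m,\qquad C_1\theta^{-2}\eps_0m^2.
\]
If $\eps_0$ is small, then $R\ge1$ and each of them is at most $m/4$. Hence
$m\le4C_1e^{1/(4m)}\delta$. Decreasing $\eps_0$ once more, we get
$\delta\ge e^{-1/m}$. This proves \eqref{stab} and Theorem~\ref{thm1}.

\section{Proof of Theorem~\ref{thm2}}\label{sec3}

\subsection*{Preliminaries}
We take $\D u=e(u)$, and let $V$ be the space of all complex symmetric forms on
$\Sym$, which we complexify from now on. By Korn's inequalities, the Dirichlet
problem is well posed, and $\delta$ is bounded by a constant times the
$H^{1/2}\to H^{-1/2}$ norm of $\Lambda_A-\Lambda_{A_0}$. By Theorem~\ref{thm1} and
Lemma~\ref{algebra}, it is enough to show that every relation $K$ with values in
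$V$ vanishes. Since $A_0$ is real, we may assume that $K$ has real coefficients.

Write $p\odot a=\frac12(p\otimes a+a\otimes p)$. The acoustic tensor $\Gamma(p)$ is
the symmetric matrix defined by
\begin{equation}\label{pair}
a\cdot\Gamma(p)a=A_0(p\odot a,p\odot a)=p\cdot\Gamma(a)p.
\end{equation}
The sextic $f=\det\Gamma$ is positive on $\R^3\setminus0$, so the curve
$\mathcal C=\{f=0\}\subset\mathbb{CP}^2$ has no real points. A complex form of odd
degree has a zero on the real unit sphere, by the Borsuk--Ulam theorem. Hence all
irreducible factors of $f$ have even degree. A multiple factor is therefore
quadratic and unique, and so it is a multiple of a real definite form $q$. There
are three cases:
\[
f\text{ has no multiple factor},\qquad f=q^2q'\text{ with }q'\notin\R q,
\qquad f=q^3.
\]
We write $\Q$ for the conic $\{q=0\}$. The word \emph{generic} will mean outside a
proper algebraic subset.

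\subsection{Plane solutions}
Let $L\subset\R^3$ be a plane through the origin, with orthonormal basis
$\omega_1,\omega_2$ and unit normal $\nu$. We also view it as a real line in
$\mathbb{CP}^2$. We describe the solutions that depend only on
$x_j=\omega_j\cdot x$, $j=1,2$, using Stroh's formalism \cite{Ting}. To a gradient
$g=(g_1,g_2)\in\C^3\times\C^3$ we associate its strain and its tractions,
\[
e(g)=\omega_1\odot g_1+\omega_2\odot g_2,\qquad t_j(g)=(A_0e(g))\omega_j.
\]
The map $e$ sends $\C^6$ onto the hyperplane
\[
H_L=\{e\in\Sym:\ \nu\cdot e\nu=0\}.
\]
Its kernel is spanned by the infinitesimal rotation $r=(\omega_2,-\omega_1)$.

Since $\Gamma(\omega_2)$ is invertible, the conditions
\[
(\sN g)_1=g_2,\qquad t_2(\sN g)=-t_1(g)
\]
define a real $6\times6$ matrix $\sN$. The gradients of plane solutions are
exactly the solutions of $\partial_2g=\sN\partial_1g$. The characteristic
polynomial of $\sN$ is a constant multiple of $f(\omega_1+z\omega_2)$. Thus the
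eigenvalues $z$ correspond to the points $p=\omega_1+z\omega_2$ of
$L\cap\mathcal C$, and the eigenvectors are $(a,za)$ with $\Gamma(p)a=0$. Let $G_p$
be the generalized eigenspace, and write $r=\sum r_p$ with $r_p\in G_p$.

\begin{lemma}\label{orth}
If $p\ne p'$ are points of $L\cap\mathcal C$ and $\xi\in L$, then $e(G_p)$ and
$e(G_{p'})$ are orthogonal with respect to $K(\xi)$.
\end{lemma}

\begin{proof}
Take $g\in G_p$, $g'\in G_{p'}$, and $t,t'\in\C$. Apply \eqref{relation} at $x=0$
to the solutions with gradients $e^{t(x_1+x_2\sN)}g$ and $e^{t'(x_1+x_2\sN)}g'$.
On their tensor product, $\partial_1$ acts as $t+t'$, and $\partial_2$ acts as
\[
tz+t'z'+t(\sN-z)\otimes1+t'\,1\otimes(\sN-z').
\]
The last two terms commute and are nilpotent. Taylor's formula shows that
$K(tp+t'p')(e(g),e(g'))$ is a linear combination of the values
\[
(\partial_{\omega_2}^{\,i+j}K)(tp+t'p')
\big(e((\sN-z)^ig),e((\sN-z')^jg')\big),\qquad i+j\ge1.
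\]
The vectors $tp+t'p'$ fill the complexification of $L$. The claim follows by
induction on the sum of the nilpotency orders of $g$ and $g'$.
\end{proof}

\begin{lemma}\label{cyclic}
For generic $L$ and every $p\in L\cap\mathcal C$, we have $r_p\notin(\sN-z)G_p$.
In particular, $r_p\ne0$.
\end{lemma}

\begin{proof}
Set $J(g,g')=g_1\cdot t_2(g')+g_1'\cdot t_2(g)$. Then
$J(\sN g,g')=g_2\cdot t_2(g')-g_1'\cdot t_1(g)$. This is symmetric in $g,g'$,
because $g_1\cdot t_1(g')+g_2\cdot t_2(g')=A_0(e(g),e(g'))$ is. So for an
eigenvector $g=(a,za)$, the functional $J(g,\cdot)$ vanishes on $(\sN-z)G_p$ and
on the other generalized eigenspaces. Therefore
\[
J(g,r_p)=J(g,r)=\omega_2\cdot\sigma\omega_2,\qquad\sigma=A_0(p\odot a),
\]
and it suffices to make this number nonzero for some $a$.

We have $\sigma\ne0$ and $\sigma p=\Gamma(p)a=0$. Thus $\sigma$ is a nonzero
quadratic form on $\C^3/\C p$, and $\omega_2\cdot\sigma\omega_2=0$ means that it
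vanishes on $L$. For given $p$ and $a$, this happens for at most two complex lines
through $p$. The pairs $(p,L)$ for which it happens for all $a\in\ker\Gamma(p)$
thus form a constructible set of dimension at most one. A generic $L$ occurs in no
such pair.
\end{proof}

For generic $L$, let $X_L\subset H_L$ be the span of the $e(r_p)$. Its dimension
is one less than the number of distinct points of $L\cap\mathcal C$. Since
$e(r)=0$, Lemma~\ref{orth} gives, for $\xi\in L$ and $g\in G_p$,
\[
K(\xi)(e(r_p),e(g))=K(\xi)(e(r),e(g))=0.
\]
Using Lemma~\ref{orth} again for the other eigenspaces, we obtain
\begin{equation}\label{radical}
K(\xi)(X_L,H_L)=0\qquad\text{for all }\xi\in L.
\end{equation}

\subsection{No multiple factor}
In this case a generic $L$ meets $\mathcal C$ in six points, so $X_L=H_L$. By
\eqref{radical}, for generic $\xi$ the quadratic form $K(\xi)$ vanishes on $H_L$
for infinitely many $L\ni\xi$. A nonzero quadratic form vanishes on at most two
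hyperplanes. Hence $K=0$.

\subsection{A double conic}
Let $f=q^2q'$ and suppose that $K\ne0$. A generic $L$ meets $\mathcal C$ in two
simple points and in two double points $p,\bar p\in\Q$. Thus $\dim X_L=3$, and
$H_L/X_L$ is the direct sum of the images of $G_p$ and $G_{\bar p}$. These images
are conjugate lines, and they are orthogonal for $K(\xi)$. For real $\xi\in L$,
the restriction of $K(\xi)$ to $H_L$ therefore has rank $0$ or $2$. By the
preceding paragraph, rank $0$ is not generic. So for generic pairs $\xi\in L$, the
restriction has rank $2$ and kernel $X_L$.

\begin{lemma}\label{kernel}
There is a real four-dimensional subspace $U\subset\Sym$ such that
$\ker K(\xi)=U$ and $X_L=U\cap H_L$ for generic $\xi$ and $L$.
\end{lemma}

\begin{proof}
Set $U_\xi=\ker K(\xi)$. Restriction to a hyperplane lowers the rank by at most
two, so $\dim U_\xi\ge2$. The inclusion $U_\xi\subset H_L$ either holds for
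generic pairs $\xi\in L$ or fails for generic pairs.

Suppose that it holds. Then $U_\xi\subset X_L$, and
$U_\xi\subset\bigcap_{L\ni\xi}H_L=\xi\odot\C^3$. For generic $\xi,\xi'$, spanning
a plane $L$, the subspaces $U_\xi$ and $U_{\xi'}$ of the three-dimensional space
$X_L$ have a nonzero intersection. It must be spanned by $\xi\odot\xi'$. Varying
$\xi'$, we get $U_\xi=\xi\odot\C^3$. But then $X_L$ contains
$\xi\odot\C^3+\xi'\odot\C^3$, which has dimension five. This is impossible.

So the inclusion fails, and $U_\xi+H_L=\Sym$. Hence $K(\xi)$ has rank $2$,
$\dim U_\xi=4$, and $X_L=U_\xi\cap H_L$. Note that a fixed nonzero matrix does not
lie in $H_L$ for generic $L$. Take generic planes $L_1,L_2,L_3$ and write
$X_i=X_{L_i}$. Any two of the $X_i$ are distinct and lie in a common $U_\xi$, so
they intersect in dimension two. If $X_1\cap X_3=X_2\cap X_3$, then
$X_1\cap X_2\subset H_{L_3}$, which is false for generic $L_3$. Thus these two
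intersections span $X_3$, and $X_3\subset U:=X_1+X_2$. So $U$ contains $X_L$ for
generic $L$. Since $U_\xi=X_L+X_{L'}$ for two generic planes through $\xi$, we get
$U_\xi=U$.
\end{proof}

Let $\pi\colon\Sym\to\Sym/U\cong\C^2$ be the projection; it commutes with
conjugation. For all complex $\xi$, the form $K(\xi)$ descends to $\C^2$, and it
is nondegenerate there for generic $\xi$. For generic $L$, the map $\pi$
identifies $H_L/X_L$ with $\C^2$. Hence
\[
w(p)=\pi e(G_p),\qquad w(\bar p)=\overline{w(p)}
\]
are distinct lines in $\C^2$. The space $G_p$ is two-dimensional, and by
Lemma~\ref{cyclic} it is spanned by $r_p$ and the eigenvectors. Therefore
$w(p)=\pi(p\odot\ker\Gamma(p))$. This depends rationally on $p$, so $w$ extends to
a holomorphic map $w\colon\Q\to\mathbb{CP}^1$. It commutes with conjugation, and
it is not constant.

Apply \eqref{relation} to the solutions $ae^{tp\cdot x}$ and $a'e^{t'p'\cdot x}$,
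where $p,p'\in\Q$ and $\Gamma(p)a=\Gamma(p')a'=0$. By continuity, we obtain
\begin{equation}\label{worth}
K(\xi)(w(p),w(p'))=0\quad\text{if $p\ne p'$ and $\xi$ is on the line through $p,p'$.}
\end{equation}
Since $w$ is onto, there is $p_1$ with $w(p_1)$ real. Then $p_2=\bar p_1$ is
different from $p_1$, and $w(p_2)=w(p_1)$. For generic $p_1',p_2'\in\Q$, the lines
$p_1p_1'$ and $p_2p_2'$ meet at a generic point $\xi$. By \eqref{worth}, both
$w(p_1')$ and $w(p_2')$ equal the $K(\xi)$-orthogonal complement of $w(p_1)$. So
$w$ is constant. This contradiction shows that $K=0$.

\subsection{A triple conic}
The next lemma shows that the third case is excluded by our hypothesis. It
completes the proof of Theorem~\ref{thm2}.

\begin{lemma}\label{cube}
If $A_0$ is positive definite and $f=q^3$, then $A_0$ is affinely isotropic.
\end{lemma}

\begin{proof}
After a linear change of variables, $q$ is a multiple of $\zeta\cdot\zeta$. We
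first show that
\begin{equation}\label{long}
\Gamma(p)p=0\quad\text{on }\Q.
\end{equation}
This is clear if $\Gamma$ vanishes on $\Q$. Otherwise, $\ker\Gamma(p)$ has
dimension one or two at generic $p\in\Q$. Let $\mathcal B_v$ be the restriction of
the form $\partial_v\Gamma(p)$ to $\ker\Gamma(p)$. It vanishes for $v$ tangent to
the cone $q=0$, since the rank is locally constant on the cone. For transversal
$v$, taking a Schur complement gives
\[
f(p+tv)=(c+O(t))\det\big(t\mathcal B_v+O(t^2)\big),\qquad c\ne0.
\]
The left side vanishes to order exactly three. So $\mathcal B_v=0$ if the kernel
has dimension one, and $\mathcal B_v$ has rank one if it has dimension two. In
both cases there is $a\ne0$ in the kernel, unique up to scale, with
$a\cdot\partial_v\Gamma(p)a=0$ for all $v$. By \eqref{pair}, this means that
$a=a(p)$ is the unique projective solution of
\[
\Gamma(p)a=0,\qquad\Gamma(a)p=0.
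\]

The second equation shows that $a(p)\in\Q$. The rational map $p\mapsto a(p)$
extends to a holomorphic self-map of $\Q$ commuting with conjugation. It is not
constant, as $\Q$ has no real points. By symmetry and uniqueness, it is an
involution. Identify $\Q$ with the Riemann sphere so that conjugation becomes the
antipodal map. Automorphisms commuting with the antipodal map are rotations, so
$a$ is the identity or a half-turn. A half-turn sends some $p$ to $\bar p$. Then
$\Gamma(p)\bar p=0$, and the real nonzero strain $p\odot\bar p$ has zero energy,
which is impossible. This proves \eqref{long}.

The quartic $\zeta\cdot\Gamma(\zeta)\zeta$ has gradient $4\Gamma(\zeta)\zeta$. By
\eqref{long}, it equals $\alpha(\zeta\cdot\zeta)^2$ for some $\alpha>0$.
Biquadratic forms symmetric in $(\zeta,a)$ form a space of dimension $21$, and
restriction to $a=\zeta$ maps it onto the $15$-dimensional space of quartics. The
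kernel therefore consists of the forms $(\zeta\times a)\cdot S(\zeta\times a)$,
with $S$ symmetric. Hence
\[
a\cdot\Gamma(\zeta)a=\alpha(a\cdot\zeta)^2+(\zeta\times a)\cdot S(\zeta\times a).
\]
For real unit $\zeta$, this gives $f(\zeta)=\alpha\,\zeta\cdot(\adj S)\zeta$. So
$\adj S$, and with it $S$, is a nonzero multiple of the identity. Thus $\Gamma$ is
the acoustic tensor of an isotropic tensor.

Finally, $\Gamma$ determines $A_0$. Indeed, a tensor with $\Gamma=0$ is
antisymmetric in its second and fourth indices and symmetric in its first two.
Such a tensor vanishes, because the two transpositions are conjugate in the group
they generate.
\end{proof}

\section{Proof of Theorem~\ref{thm3}}\label{sec4}

Let $A_0$ be isotropic with Lam\'e constants $\lambda,\mu$, and set
$\gamma=(\lambda+\mu)/(2\mu)$. For $\zeta\cdot\zeta=0$ and $a\in\C^3$, a direct
computation shows that
\begin{equation}\label{sol}
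u=\big((1+\gamma)a-\gamma(a\cdot x)\zeta\big)e^{\zeta\cdot x}
\end{equation}
is a solution, with strain
$e(u)=(a\odot\zeta-\gamma(a\cdot x)\zeta\otimes\zeta)e^{\zeta\cdot x}$. Solutions
of this kind were used in \cite{Ike,YZ}. By \eqref{K0},
\begin{multline}\label{K0ab}
K_0(\xi)(a\odot\zeta,b\odot\eta)=(a\cdot Qb)(\zeta\cdot Q\eta)
+(a\cdot Q\eta)(b\cdot Q\zeta)\\
-(\xi\cdot\xi)^2(a\cdot\zeta)(b\cdot\eta).
\end{multline}

\subsection{The linearized problem}

\begin{lemma}\label{isrel}
The polynomial $K_0$ is a relation.
\end{lemma}

\begin{proof}
On a ball, every solution has the Papkovich--Neuber form
$u=(1+2\gamma)\psi-\gamma\nabla(x\cdot\psi)-\nabla\psi_0$, with $\psi$ and
$\psi_0$ harmonic. Harmonic functions are locally limits of linear combinations of
harmonic exponentials, and $\psi=ae^{\zeta\cdot x}$ gives \eqref{sol}. It is
therefore enough to verify \eqref{relation} when each of the two strains is
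replaced by a field of the form $a\odot\zeta\,e^{\zeta\cdot x}$ or
$x_j\,\zeta\otimes\zeta\,e^{\zeta\cdot x}$, with $\zeta$ null. At $x=0$, each
factor $x_j$ produces a derivative of $K_0$ in $\xi_j$. The span of these fields
is translation invariant, so it suffices to check the identity at $x=0$.

Let $\zeta,\eta$ be null. At $\xi=\zeta+\eta$ we have
$Q\zeta=-(\xi\cdot\xi)\eta$ and $Q\eta=-(\xi\cdot\xi)\zeta$, so \eqref{K0ab}
vanishes. The function
\[
h(\xi)=\zeta\cdot Q(\xi)\eta=(\xi\cdot\xi)(\zeta\cdot\eta)-2(\xi\cdot\zeta)(\xi\cdot\eta)
\]
vanishes at $\zeta+\eta$ together with its gradient. By \eqref{K0ab},
\[
K_0(\xi)(\zeta\otimes\zeta,b\odot\eta)=2h(\xi)\,b\cdot Q(\xi)\zeta,\qquad
K_0(\xi)(\zeta\otimes\zeta,\eta\otimes\eta)=2h(\xi)^2.
\]
So the first derivatives of the former and the second derivatives of the latter
vanish at $\zeta+\eta$, as required.
\end{proof}

\begin{lemma}\label{allrel}
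If $K$ is a relation with values in symmetric forms on $\Sym$, then $K(\xi)$ is a
multiple of $K_0(\xi)$ for every real $\xi\ne0$.
\end{lemma}

\begin{proof}
In the notation of Section~\ref{sec3}, $L\cap\mathcal C$ consists of
$p=\omega_1+\ii\omega_2$ and $\bar p$. The space $G_p$ contains the eigenvectors
with $a=p$ and $a=\nu$. Take \eqref{sol} with $\zeta=p$ and $a=\bar p$. Its
gradient has the form $e^{p\cdot x}(g+(\bar p\cdot x)g')$, where $g'$ is an
eigenvector and $e(g)=p\odot\bar p$. Stroh's equation at $x=0$ gives
$(\sN-\ii)g=-2\ii g'$, so $g\in G_p$. Hence $e(G_p)=p\odot\C^3$.

Choose coordinates with $\xi$ along the first axis, and let Greek indices take the
values $2,3$. Let $\omega_1=\xi/|\xi|$, and let $\omega_2\perp\xi$ be any unit
vector. By Lemma~\ref{orth}, the tensor $F=K(\xi)$ satisfies
$F_{ijkl}p_j\bar p_l=0$ for all $i,k$. Replacing $\omega_2$ by $-\omega_2$ and
polarizing, we get
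\begin{equation}\label{lin}
F_{i\alpha k\beta}+F_{i\beta k\alpha}=-2F_{i1k1}\delta_{\alpha\beta},\qquad
F_{i\alpha k1}=F_{i1k\alpha}.
\end{equation}
By Lemma~\ref{isrel}, $K_0(\xi)$ satisfies \eqref{lin} as well, and
$K_0(\xi)_{1111}=|\xi|^4$. So it suffices to show that \eqref{lin} and
$F_{1111}=0$ imply $F=0$.

The first equation with $i=k=1$ gives $F_{1\alpha1\beta}=0$. The second, with
$(i,k)=(1,\beta)$, then gives $F_{11\alpha\beta}=0$. The second equation with Greek
$i,k$ shows that $F_{1\alpha\beta\rho}$ is symmetric in $\alpha,\beta,\rho$. The
first, with $(i,k)=(1,\rho)$, now reads
$F_{1\alpha\beta\rho}=-F_{111\rho}\delta_{\alpha\beta}$. Comparing the indices
$(\alpha,\alpha,\rho)$ and $(\alpha,\rho,\alpha)$ for $\alpha\ne\rho$, we see that
both sides vanish. Finally, the first equation with Greek $i,k$ says that the
purely Greek part of $F$ is antisymmetric in its second and fourth indices. It
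vanishes as at the end of the proof of Lemma~\ref{cube}.
\end{proof}

\subsection{Completion of the proof}
Part (a) follows by integrating \eqref{relation} for $K_0$ against $\phi$. Indeed,
solutions are smooth in $\Mint$, and $K_0$ is even.

For part (b), let $V$ be the space of complex tensors annihilated by $\ell$. By
Lemma~\ref{allrel}, a relation with values in $V$ vanishes at every real $\xi$
with $\ell(K_0(\xi))\ne0$, and hence identically. So $V$ satisfies the conditions
of Lemma~\ref{algebra}. Since $\ell(B)\ge0$, Lemma~\ref{quadratic} with $a=0$ and
linear displacements $u,v$ gives
\[
\int_M\dist(B,V)\dd x=C\,\ell\Big(\int_MB\dd x\Big)\le C_*(m^2+\delta).
\]
This is \eqref{near}, and the argument of Section~\ref{sec2} proves \eqref{stab}.

\section{Proof of Corollary~\ref{cor}}

By \eqref{K0}, $K_0(\xi)_{ijkl}$ equals $8\xi_i\xi_j\xi_k\xi_l$ modulo
$\xi\cdot\xi$, so no component of $K_0$ vanishes identically. Case (i) is
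therefore Theorem~\ref{thm3}(b) with $\ell(A)=\pm A_{ijkl}$. In case (ii), the
component $A_{1113}$ vanishes, as it does for $A_0$, so (i) applies.

In case (iii), the symmetric matrix $\sum_kA_{ikjk}(x)$ is invariant under a group
conjugate to that of the cube. It is thus a multiple of the identity. So
$\ell(A)=\sum_kA_{1k2k}$ vanishes on both $A(x)$ and $A_0$. On the other hand,
$Q^2=|\xi|^4\Id$ and $\tr Q=|\xi|^2$ give
$\ell(K_0(\xi))=-2\xi_1\xi_2|\xi|^2$. Theorem~\ref{thm3}(b) applies again.

\end{document}
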